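\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=26truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\newcommand{\lF}{\mathbb{F}}
\newcommand{\lC}{\mathbb{C}}
\newcommand{\lQ}{\mathbb{Q}}
\newcommand{\lZ}{\mathbb{Z}}
\newcommand{\lP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Sc}{\Sigma_{\mathrm{c}}}

\title[The failure of Wirsing's conjecture]{The failure of Wirsing's conjecture over some global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

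\begin{document}

\begin{abstract}
Wirsing's conjecture predicts that the exponent of approximation to a transcendental number by algebraic numbers of degree at most $n$ is at least $n$.
The statement makes sense over every global field.
We show that, for every large $n$, it is false over suitable function fields of curves over finite fields.
The cases of $\lQ$ and $\lF_q(T)$ remain open.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a real number $\xi$, let $w_n^*(\xi)$ be the supremum of the $w$ such that $0<|\xi-\alpha|\le H(\alpha)^{-w-1}$ for infinitely many algebraic numbers $\alpha$ of degree at most $n$.
These exponents underlie Koksma's version of Mahler's classification.
Almost every $\xi$ satisfies $w_n^*(\xi)=n$.
Wirsing's conjecture, which goes back to \cite{Wir61}, asserts that $w_n^*(\xi)\ge n$ for every transcendental $\xi$.
The case $n=1$ is Dirichlet's theorem, the case $n=2$ is due to Davenport and Schmidt \cite{DS67}, and all other cases are open.
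Wirsing proved the lower bound $(n+1)/2$.
For large $n$, this was improved to $n/\sqrt3$ by Badziahin and Schleischitz \cite{BS21}, and to $n/(2-\log2)$ by Po\"els \cite{Poe}.
Two related statements are known to be false: the analogue for arbitrary pairs of linear forms \cite{DS68}, and the analogue for cubic algebraic integers \cite{Roy03}.
See \cite{Bug04} for the background and \cite{Dix26} for the $p$-adic problem.

For Laurent series over $\lF_q$, Guntermann \cite{Gun96} obtained the bound $(n+1)/2$, and Bell and Bugeaud \cite{BB22} showed that the typical value is again $n$.
Since Mahler \cite{Mah49}, the Frobenius map has served to produce series that are unusually \emph{well} approximable.
Ooto \cite{Oot19} constructed $T$-numbers in this way.

In this paper, we use the Frobenius map to produce series that are unusually \emph{badly} approximable.

\begin{thm}\label{thm:intro}
Let $n\ge10^8$.
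For every sufficiently large prime $p$, Wirsing's conjecture in degree $n$ is false over some global field of characteristic $p$.
\end{thm}

To our knowledge, the conjecture had not been decided over any global field for any $n\ge3$.
The known lower bounds rest on the geometry of numbers and on resultants, which are available over all global fields.
Theorem \ref{thm:intro} shows that no argument of this generality can prove the conjecture.
Our field depends on $n$ and $p$, and we do not control its genus.
In particular, we do not settle the conjecture over $\lQ$ or $\lF_q(T)$.

The strategy is as follows.
We look for a chain of polynomials $P_i$ with slowly growing heights, such that $P_i(\xi)$ is slightly smaller than Dirichlet's theorem predicts and $P_i'(\xi)$ is small too.
The roots of the $P_i$ are then poor approximations to $\xi$, while the $P_i$ leave no room for other good polynomials.
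If $\xi$ satisfies an equation of Mahler's type, the Frobenius map generates the whole chain from a finite part of it.
We treat the coefficients of this finite part as indeterminates, and obtain the base field as the function field of a curve in the space of coefficients.
A curve with the required heights exists unless a Liouville inequality forbids it.
This principle is a form of the duality of Boucksom, Demailly, P\u{a}un and Peternell \cite{BDPP}, and was applied to heights by Ben Yaacov and Hrushovski \cite{BH22}.
Our main task is to show that no polynomial in the coefficients of the chain yields such an inequality (Propositions \ref{prop:key} and \ref{prop:adm}).

Section \ref{sec:main} contains the definitions and the precise statements.
Section \ref{sec:pre} bounds orders of vanishing of polynomials in the coefficients.
The main results are proved in Section \ref{sec:proof}, and the geometric facts used to construct the curve are proved in Appendix \ref{sec:app}.

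\section{Notation and Main results}\label{sec:main}

Let $q$ be a power of a prime $p$, and put $K=\lF_q((T^{-1}))$.
Let $v$ be the valuation with $v(T^{-1})=1$, extended to $\overline K$, and put $|\cdot|=q^{-v(\cdot)}$.
Let $F$ be a finite extension of $\lF_q(T)$ contained in $K$.
Thus $F$ is a global field, and $K$ is its completion at a place of degree one.
The \textit{logarithmic height} of a non-zero $P=\sum p_tX^t\in F[X]$ is
\[
h(P)=-\sum_w\deg(w)\min_t w(p_t),
\]
where $w$ runs over the places of $F$.
We extend $h$ to $\overline F[X]$ in the usual way and write $h(\beta)=h(X-\beta)$.
If $\deg P\le n$, then
\begin{equation}\label{eq:translate}
|h(P(X+\beta))-h(P)|\le nh(\beta).
\end{equation}
For $\alpha\in\overline F\subset\overline K$ with minimal polynomial $P$ over $F$, we put $H(\alpha)=q^{h(P)}$.
For $\xi\in K$, we define $w_n^*(\xi;F)$ as the supremum of the $w$ such that
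\[
0<|\xi-\alpha|\le H(\alpha)^{-w-1}
\]
for infinitely many $\alpha$ of degree at most $n$ over $F$.
For $F=\lF_q(T)$, these are the usual height and the usual exponent.
By the Riemann--Roch theorem, Dirichlet's theorem holds over $F$ with the same exponent as over $\lF_q(T)$.
\textit{Wirsing's conjecture over $F$} is the assertion that $w_n^*(\xi;F)\ge n$ for every transcendental $\xi\in K$.

We first obtain an algebraic counterexample.

\begin{thm}\label{thm:main}
For every $n\ge10^8$, there exist $\varepsilon>0$ and $p_0$ with the following property.
For every prime $p\ge p_0$, there exist powers $q,r$ of $p$, a field $F$ as above, and $\xi\in K$ such that
\[
\xi^r-\xi\in F,\qquad [F(\xi):F]>n,\qquad w_n^*(\xi;F)\le n-\varepsilon.
\]
\end{thm}

It can be deformed into uncountably many transcendental ones.

\begin{thm}\label{thm:main2}
In Theorem \ref{thm:main}, one can arrange that $F$ contains an element $g$ with $0<|g|<1$ and the following property.
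For every increasing sequence ${\bf s}=(s_j)_{j\ge1}$ of positive integers with $s_{j+1}-s_j\to\infty$, the series
\[
\xi_{\bf s}=\xi+\sum_{j=1}^\infty g^{r^{s_j}}
\]
is transcendental over $F$ and satisfies $w_n^*(\xi_{\bf s};F)\le n-\varepsilon$.
\end{thm}

We have not optimized the bound $10^8$, and our $\varepsilon$ is extremely small.

\begin{prob}
Can one take $F=\lF_q(T)$ in Theorem \ref{thm:main}?
Can one take $n=3$?
\end{prob}

\section{Preliminaries}\label{sec:pre}

We fix $n\ge10^8$ and put $N=n+1$.
Let $\Bbbk$ be an algebraically closed field, and let $V_l$ be the space of polynomials in $X$ of degree at most $l$.

A \textit{system} is a finite family of polynomials $P_i\in V_n$ with independent indeterminate coefficients, which we call \textit{variables}.
Each $P_i$ has a \textit{branch} $\sigma_i\in\{0,1\}$ and rational weights $(A_i,B_i)$ with $A_i>2B_i\ge0$.
``The weight'' of $P_i$ means $A_i$.
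A system may also contain one scalar variable $g$ of rational weight $A_g>0$, and it must do so if some $\sigma_i=1$.
We denote by $W$ the largest weight in the system.
A \textit{form} is a non-zero polynomial $R$ over $\Bbbk$ in the variables which is homogeneous, of degree $d_i$ say, in each $P_i$.
We put $d_g=\deg_gR$.
Sums over the variables include $g$.

For $x$ in an extension field of $\Bbbk$, write
\[
P_i(X)=\sum_{t=0}^ny_{i,t}(X-x-\sigma_ig)^t.
\]
Give $y_{i,0},y_{i,1},g$ the weights $A_i,B_i,A_g$, and give the other $y_{i,t}$ the weight $0$.
Let $\nu_x(R)$ be the least weight of a monomial of $R$ in these coordinates.
From now on $x$ is an indeterminate, and $\nu=\nu_x$.
This valuation is also defined on polynomials with coefficients in $\Bbbk[x]$.
For a form $R$ and $c\in\Bbbk$, we have $\nu(R)\le\nu_c(R)$.
We write $\bar\nu$ for the valuation obtained from $\nu$ by changing all the branches to $0$.

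A family of positive numbers $k_i$, called \textit{prices}, is \textit{admissible} if
\[
\nu(R)\le\sum k_id_i\qquad\text{for every form }R.
\]
The prices will become the heights of the $P_i$.

\begin{lem}\label{lem:basic}
Let $R$ be a form.
\begin{enumerate}
\item If $\Phi$ has degree $D$ in $x$ and leading coefficient $R$, then $\nu(\Phi)\le\nu(R)+DW$.
\item Every non-empty finite set $\Xi\subset\Bbbk$ contains a $c$ with $\nu_c(R)\le\nu(R)+nW\sum d_i/\#\Xi$.
\item Let $I$ be a set of variables which contains either $g$ and all variables of branch $1$, or none of these.
Let $R'$ be a non-zero coefficient of $R$ with respect to the variables in $I$.
Then $\nu_c(R)\le\nu_c(R')+\sum_{i\in I}A_id_i$ for every $c$.
\item If $g^sR_0$ is the term of $R$ of lowest degree in $g$, then $\nu(R)\le sA_g+\bar\nu(R_0)$.
\item Let the system be the disjoint union of two systems with admissible prices, and let $W_1$ be the largest weight of the first.
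Adding $nW_1$ to the prices of the second gives admissible prices on the union.
\end{enumerate}
Statements {\rm(3)}, with $c=x$, and {\rm(4)} also hold for coefficients in $\Bbbk[x]$.
\end{lem}

\begin{proof}
Replacing $x$ by $x+z$ changes each $y_{i,t}$ by a multiple of $z$.
If we do this in a monomial of weight $w$, the coefficient of $z^l$ has valuation at least $w-lW$.
Since $R$ is the coefficient of $z^D$ in $\Phi(x+z)$, we get (1).

Let $f(x)$ be the coefficient in $R$ of a monomial of weight $\nu(R)$.
The same observation with $z=c-x$ gives $\nu_c(R)\le\nu(R)+W\ord_cf$.
As $\deg f\le n\sum d_i$, we get (2).

For (3), change the weights in $I$ to zero.
This lowers the valuation by at most $\sum_IA_id_i$, and the new valuation is the least valuation of a coefficient.
For (4), look at the monomials of degree $s$ in $g$.

For (5), expand $R$ in the coordinates at $x$ of the second system.
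Some monomial of weight at most $\sum k_id_i$ occurs, and its coefficient has degree at most $n\sum d_i$ in $x$, both sums being over the second system.
Apply (1) to this coefficient.
\end{proof}

In the rest of this section, systems do not contain $g$.
We find monomials of small weight by taking successive leading coefficients, as in the definition of a flag valuation.

Let $\Phi\ne0$ be a polynomial in $x$ and the variables, homogeneous in each variable, with $\deg_x\Phi\le D$.
Let $P_i\in V_l$ $(i\in I)$ be some of the variables, and let $d$ be the total degree of $\Phi$ in them.
Substitute $P_i=y_i+(X-x)Q_i$, where the $Q_i\in V_{l-1}$ are new variables.
Choose a monomial $\prod y_i^{j_i}$ of least total degree $j$, and let $\Phi'$ be its coefficient.
We call the passage from $(\Phi,D)$ to $(\Phi',D')$ a \textit{step}, where
\[
D'=D+d-(l+1)j.
\]

\begin{lem}\label{lem:step}
We have $\deg_x\Phi'\le D'$. In particular, $D'\ge0$.
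\end{lem}

\begin{proof}
For $Y\in V_l$, substitute $P_i=u_iY+(X-x)Q_i$ instead.
Then $y_i=u_iY(x)$, and the quotient by $X-x$ changes by a multiple of $u_i$.
By the minimality of $j$,
\begin{equation}\label{eq:direction}
\text{the coefficient of }\textstyle\prod u_i^{j_i}\text{ is }Y(x)^j\Phi'.
\end{equation}
For $Y=X^l$, this coefficient has degree at most $D+d-j$ in $x$.
\end{proof}

A \textit{reduction} is a sequence of steps, labelled by non-increasing real \textit{levels}, such that each $P_i$ is treated once at a level $\ge A_i$ (its first step), and its quotient $Q_i$ is treated once at a level $\ge2B_i$ (its second step).
Let $D(t)$ be the value of $D$ after all steps of level greater than $t$.

\begin{lem}\label{lem:reduction}
If a reduction starts from $(\Phi,D_0)$ and all its levels are at most $t^*$, then
\[
N\nu(\Phi)\le t^*D_0+\sum_{\rm steps}(\text{level})\cdot d-\int_0^{t^*}D(t)\,dt.
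\]
\end{lem}

\begin{proof}
Let $j_i,j_i'$ be the exponents chosen in the two steps of $P_i$.
The reduction ends with the coefficient of $\prod y_{i,0}^{j_i}y_{i,1}^{j_i'}$ in $\Phi$, which is non-zero.
Since $N\le2n$, we obtain
\[
N\nu(\Phi)\le N\sum(A_ij_i+B_ij_i')\le\sum_{\rm steps}(\text{level})\cdot(l+1)j.
\]
Now write $(l+1)j=d+D-D'$ and sum by parts.
\end{proof}

We shall use two theorems on tensor products.
The \textit{total weight} of a filtered vector space is the sum of the jumps of the filtration, counted with multiplicity.
If a space carries finitely many filtrations, the \textit{slope} of a non-zero subspace is the mean of its total weights divided by its dimension.
A class $\beta\in N_1(\cY)_{\mathbb R}$ on a smooth projective variety $\cY$ is \textit{movable} if it is non-negative on effective divisors.
The \textit{slope} of a torsion-free sheaf is then $\beta\cdot c_1/\mathrm{rank}$.
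In both settings, $\mu_{\max}$ denotes the largest slope of a subobject.

\begin{thm}\label{thm:tensor}
The maximum $\mu_{\max}$ is attained, and $\mu_{\max}(\cE\otimes\cE')=\mu_{\max}(\cE)+\mu_{\max}(\cE')$, in each of the following cases.
\begin{enumerate}
\item Finite-dimensional spaces with filtrations indexed by a fixed finite set, in characteristic zero {\rm(\cite[Section 4]{FW94}; see also \cite{And11})}.
\item Torsion-free sheaves on a smooth complex projective variety with a movable class, the tensor product being replaced by its reflexive hull {\rm(\cite[Sections 2 and 4]{GKP16})}.
\end{enumerate}
\end{thm}

The next lemma says that a polynomial which vanishes almost as much as its degree allows is almost an invariant.

\begin{lem}\label{lem:invariant}
Let $\Bbbk$ have characteristic zero, and let $\Xi\subset\Bbbk$ have $l+2$ elements.
Let $\Omega\ne0$ be a homogeneous polynomial of degree $d$ in several $P_i\in V_l$.
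For $c\in\Xi$, let $j_c$ be its order along $\{P_i(c)=0\text{ for all }i\}$, and put
\[
\Delta=d-\frac{l+1}{l+2}\sum_{c\in\Xi}j_c.
\]
Then $\Delta\ge0$.
For every $\gamma\in GL(V_l)$, the polynomial $\gamma\Omega$ is the image of $\Omega$ under an element of order at most $2(l+2)^3\Delta$ of the enveloping algebra of $\mathfrak{gl}(V_l)$.
In particular, if $\Delta=0$, then $\Omega$ is invariant under $SL(V_l)$.
\end{lem}

\begin{proof}
Let $I\subset\Xi$ have $l+1$ elements, and put $\Delta_I=d-\sum_{c\in I}j_c$.
The values at the points of $I$ are coordinates on $V_l$.
The degree of any monomial of $\Omega$ in the values at $c\in I$ lies in $[j_c,j_c+\Delta_I]$.
The mean of the $\Delta_I$ is $\Delta$, so $0\le\Delta_I\le(l+2)\Delta$.

Let $G_{I,c}$ be the one-parameter group scaling the coordinate at $c$, and let $\theta$ be its infinitesimal generator.
Since $\Omega$ is a sum of at most $\Delta_I+1$ eigenvectors of $\theta$, the orbit $G_{I,c}\Omega$ lies in the span of $\Omega,\theta\Omega,\dots,\theta^{\Delta_I}\Omega$.
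Up to a scalar, $\theta$ is the map $P\mapsto P(c)\prod_{c'\in I\setminus\{c\}}(X-c')$.
For fixed $c$, these products span $V_l$ as $I$ varies, so the $\theta$ span $\mathfrak{gl}(V_l)$.
A product of $(l+1)^2$ groups $G_{I,c}$ therefore contains a dense open subset of $GL(V_l)$, and every $\gamma$ is a product of $2(l+1)^2$ elements of such groups.
As conjugation preserves the order in the enveloping algebra, the lemma follows.
\end{proof}

Put $c_0=(4N^3)^{-1}(2N)^{-N^2}$.

\begin{lem}\label{lem:cost}
Let $\Bbbk$ have characteristic zero.
Let $f$ be a form in variables $S_i\in V_{n-2}$ which are divided into blocks $I_s$.
Suppose that the variables in $I_s$ have weights $(t_s,0)$ and total degree $b_s$.
For each $s$, let $U_s\subset I_s$, let $(z_i)_{i\in U_s}$ be linearly independent in $V_{n-2}$, and suppose that $f$ has order at least $o_s$ along $\{S_i=z_i\text{ for }i\in U_s\}$.
Then
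\[
(N-2)\nu(f)\le\sum_st_s\bigl(b_s-c_0\max(0,o_s-b_s/N)\bigr).
\]
\end{lem}

\begin{proof}
Fix $\Xi\subset\Bbbk$ with $n$ elements.
Let $\cS_s$ be the space of homogeneous polynomials of degree $b_s$ in the block $I_s$ which satisfy the given vanishing condition.
For $c\in\Xi$, filter it by the order along $\{S_i(c)=0\text{ for }i\in I_s\}$.
We have $f\in\bigotimes\cS_s$.
If the filtrations on $\cS_s$ are scaled by $t_s$, their tensor product is $\nu_c$.
So Theorem \ref{thm:tensor}(1) gives $\nu(f)\le\sum t_s\mu_{\max}(\cS_s)$.

Drop the index $s$, and let $\cU\subset\cS$ have dimension $u\ge1$.
Regard a generator $\Omega$ of $\bigwedge^u\cU$ as an alternating polynomial in $u$ copies of the block.
Its orders $j_c$ are the total weights of $\cU$.
With $\Delta$ as in Lemma \ref{lem:invariant}, the slope of $\cU$ is $(b-\Delta/u)/(N-2)$.
Since $\Delta\ge0$, it suffices to show that $\Delta<c_0uo$ implies $o\le b/N$.

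Filter all polynomials of degree $b$ by the minimum of $o$ and the order along $\{S_i=z_i\}$.
The total weight of $\cU$ is $uo$, and an element of $\mathfrak{gl}(V_{n-2})$ lowers this filtration by at most $1$.
By Lemma \ref{lem:invariant}, every $\gamma\cU$ has total weight at least $uo-2N^3\Delta$.
Hence, for every linearly independent family $(z_i')_{i\in U}$, the elements of $\cU$ of order at least $o/2$ along $\{S_i=z_i'\}$ form a subspace of codimension at most $4N^3\Delta/o$.

Take a grid of independent families with $2N$ values in each coordinate.
It has at most $(2N)^{N^2}$ points.
If $\Delta<c_0uo$, some non-zero element of $\cU$ has order at least $o/2$ at every point of the grid.
The Schwartz--Zippel lemma with multiplicities \cite{DKSS} gives $2N\cdot o/2\le b$.
\end{proof}

We now fix $\delta>0$, sufficiently small in terms of $n$, such that $1/\delta$ is an integer multiple of $4N$.
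Put $\rho=1+\delta$.
A \textit{chain variable} has weights $(A,5\delta A)$ with $A\in\rho^{\lZ}$.
A \textit{test variable} has weights $(a,0)$.
For a form, we write $\Sc=\sum A_id_i$, summed over the chain variables.
The point of the next proposition is that the coefficient of $\Sc$ is less than $1$, however long the chain is.

\begin{prop}\label{prop:key}
Let $\Bbbk=\lC$.
Let a system consist of chain variables, at most two of each weight, and test variables of a single weight $a$.
If a form $R$ has total degree $e$ in the test variables, then
\[
N\nu(R)\le(1-36\delta)\Sc+(1+3\delta)ea.
\]
\end{prop}

\begin{proof}
Put $m=2500$.
Given $t_0>0$, put $t_s=t_0\rho^{-ms}$ for $s\in\lZ$.
For $A\in(t_{s+1},t_s]$, write $A^+=t_s$ and $A^-=t_{s+1}$.
We first prove that
\begin{equation}\label{eq:grid}
N\nu(R)\le\sum_{\rm chain}A_i^-d_i+ea^++12\delta\Sc+\delta ea.
\end{equation}

Let $I_s$ be the set of variables with weight in $(t_{s+1},t_s]$, and let $U_s$ be the set of chain variables in it, so that $\#U_s\le2m$.
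Let $b_s$ and $b_s'$ be the degrees of $R$ in $I_s$ and $U_s$, and put $\Sigma=\sum t_sb_s$.
Let $\tau$ be the valuation of $R$ when the variables in $I_s$ are given the weights $(t_s,0)$.
Then $\nu(R)\le\tau+5\delta\Sigma$.
If $N\tau\le(1-c_0/N)\Sigma$, we get $N\nu(R)\le\rho^{-m}\Sigma$ because $\delta$ is small, and \eqref{eq:grid} follows.
We may therefore assume that
\begin{equation}\label{eq:tau}
N\tau>(1-c_0/N)\Sigma.
\end{equation}

Reduce $(R,0)$ as follows.
The whole of $I_s$ is treated in one first step at level $t_s$.
The second step of a chain variable is made at level $(2B_i)^+\le11\delta A_i$, before the first step of that level.
The second steps of the test variables are made at level $0$.
If $D_s$ is the value of $D(t)$ on $(t_{s+1},t_s)$, Lemma \ref{lem:reduction} gives
\begin{equation}\label{eq:red}
N\nu(R)\le\Sigma+11\delta\Sc-(1-\rho^{-m})\sum t_sD_s.
\end{equation}
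The reduction ends with a form $f$ over $\overline{\lC(x)}$ in variables $S_i\in V_{n-2}$.
Put $u_s=\sum_{i\in I_s}(j_i+j_i')$, so that $f$ has degree $b_s-u_s$ in the block $I_s$.
Fix $G\in\lC[X]$ of degree $\ell=N-2-2m$ with distinct roots, and let $o_s$ be the order of $f$ along $\{G\mid S_i\text{ for }i\in U_s\}$.

\smallskip
\textit{Claim 1.} We have $D_s\ge b_s'-o_s-(2m+3)u_s$.

Let $(\Phi,D)$ be the pair just before the first step of $I_s$, and let $j\le u_s$ be the order in that step.
Let $o'$ be the order of $\Phi$ along $\{G\mid P_i\text{ for }i\in U_s\}$.
Choose coordinates which include the values $P_i(w)$, for $i\in I_s$ and the roots $w$ of $G$.
Take a monomial of $\Phi$ of degree $o'$ in the values with $i\in U_s$, and let $m_w$ be its degree in all the values at $w$.
Then $\sum m_w\le o'+b_s-b_s'$.
Now $\Phi$ lies in the $j$-th power of the ideal generated by the $P_i(x)$ with $i\in I_s$, hence in that of the ideal generated by $x-w$ and the $P_i(w)$.
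So the coefficient of our monomial, a non-zero polynomial in $x$ of degree at most $D$, has order at least $j-m_w$ at each $w$.
It follows that $\ell j\le D+o'+b_s-b_s'$, and
\[
D_s=D+b_s-Nj\ge b_s'-o'-(2m+2)j.
\]
The passage from $\Phi$ to $f$ differentiates at most $u_s$ times in the variables of $U_s$ and substitutes $P_i=(X-x)^2S_i$.
All its other operations act on other variables.
Hence $o_s\ge o'-u_s$, which proves the claim.

\smallskip
\textit{Claim 2.} We have $\sum t_so_s\le2\Sigma/N$ and $\sum t_su_s\le3\Sigma/N$.

Use the weights $(t_s,0)$, and let $x'$ be a new indeterminate.
Apply \eqref{eq:direction} with $Y=X-x'$.
Then $P_i(x')=(x'-x)Q_i(x')$, so no step lowers $\nu_{x'}$.
Thus $\nu_{x'}(f)\ge\tau$.

Next write $P_i=y_i+y_i'(X-x)+(X-x)(X-x')S_i$.
The pair $y_i,y_i'$ spans the same linear forms as $P_i(x),P_i(x')$.
So every monomial of $R$ has weight at least $2\tau$ if both $y_i$ and $y_i'$ have weight $t_s$.
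The coefficients are polynomials in $x$ and $x'$, so this remains true for $x'=x$.
Hence $\sum t_su_s\ge2\tau$.

The multiples of $G$ in $V_{n-2}$ form a space of dimension $2m\ge\#U_s$.
So Lemma \ref{lem:cost} applies to $f$, and gives
\[
(N-2)\tau+\sum t_su_s+c_0\sum t_s\max(0,o_s-b_s/N)\le\Sigma.
\]
Together with \eqref{eq:tau} and $\sum t_su_s\ge2\tau$, this proves the claim.

\smallskip
The two claims give $\sum t_sD_s\ge\sum t_sb_s'-(6m+11)\Sigma/N$.
We have $1-\rho^{-m}\le m\delta$, $m(6m+11)<0.4N$ and $\Sigma\le\rho^m(\Sc+ea)$.
Therefore \eqref{eq:red} implies \eqref{eq:grid}.

Finally, add $49/50$ times \eqref{eq:grid} for $t_0=a$ to $1/50$ times \eqref{eq:grid} for $t_0=a\rho^{50}$.
The mean value of $a^+$ is at most $(1+2\delta)a$.
For every $A$, either $A^-\le\rho^{-50}A$ in the first grid, or $A^-\le\rho^{-2450}A$ in the second.
So the mean value of $A^-$ is at most $(1-48\delta)A$, and the proposition follows.
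\end{proof}

\section{Proof of Main Results}\label{sec:proof}

Fix an integer $i_0$ with $\rho^{i_0}\ge100N^3/\delta$.
We define an infinite family of variables.
For each pair $(\iota,\sigma)$ with $\iota\in\lZ$ and $\sigma=0$, or with $0\le\iota\le i_0$ and $\sigma=1$, it contains the following variables of branch $\sigma$ and \textit{index} $\iota$:
\begin{itemize}
\item one chain variable of weight $\rho^\iota$;
\item for each $a=\rho^\iota(1+l\delta/(4N))$ with $l=0,\dots,4N-1$, test variables $Z_1,\dots,Z_N$ of weight $a$, said to have the \textit{label} $(a,\sigma)$.
\end{itemize}
It also contains $g$, with weight $1$ and index $0$.
The test variables will certify that there are no unwanted approximations.
The branch $1$ is needed only for Theorem \ref{thm:main2}.

We give a chain variable the price $k_i=(1-2\delta)A_i/N$, and we put $k_g=2$.
Write $k(R)=\sum k_id_i$, summed over the chain variables and $g$.

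Fix a label $(a,\sigma)$.
For any polynomial variable $P_i$, put
\[
\widetilde P_i(X)=P_i(X+\sigma_ig)\ \text{ if }a\ge10N^2,\qquad \widetilde P_i=P_i\ \text{ if }a<10N^2.
\]
For a set $J$ of at most $N/5$ chain variables with weights in $[0.9a,1.1a]$, put $e=N-\#J$ and
\[
R_J=\det\bigl(\widetilde P_i\ (i\in J),\ \widetilde Z_1,\dots,\widetilde Z_e\bigr).
\]
We give the test variables with this label the price
\[
\mu=\mu(a,\sigma)=\max_J\frac{\nu(R_J)-k(R_J)}{N-\#J},
\]
computed over $\lC$.
We fix a set $J=J(a,\sigma)$ which attains the maximum.

\begin{lem}\label{lem:J}
These data have the following properties.
\begin{enumerate}
\item $\mu\ge a/N$. If $\sigma=0$ or $a\le\rho^{i_0}$, then $\mu\ge(1+\delta/N)a/N$.
\item $\nu(R_J)\le a$, and $A_i\ge(1-\delta/2)a$ for $i\in J$.
\item $k(R_{J\setminus\{i\}})\le k(R_J)-k_i$ for $i\in J$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), compare $J$ with the empty set, and with the set consisting of the chain variable of branch $\sigma$ and weight in $[a,\rho a)$.
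Both determinants have valuation $a$ and do not involve $g$.

For (2), let $A$ be the least of $a$ and the weights in $J$.
By Lemma \ref{lem:basic}(4), we have $\nu(R_J)\le A$.
Hence $NA\ge(1-2\delta)A\,\#J+ea$.
Since $\#J\le e/4$, this gives $A\ge a/(1+\delta/2)$.

Statement (3) is clear if $a<10N^2$.
Otherwise let $u$ be the number of $i\in J$ with $\sigma_i\ne\sigma$.
A common translation does not change the determinant, so $\deg_gR_J$ is the degree of the action of translations on $\bigwedge^uV_n$.
This is the highest weight $u(N-u)$ of that representation of $SL_2$, which increases with $u$ for $u\le N/2$.
\end{proof}

\begin{prop}\label{prop:adm}
Over $\lC$, these prices are admissible on every finite subsystem.
\end{prop}

\begin{proof}
All weights lie in $\lZ[\rho,\rho^{-1}]$.
After enlarging the subsystem, we may assume that it contains $g$ and a chain variable, and that the weights of its test variables lie in the group generated by those of its chain variables.
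Let $\cX$ be the product of two projective lines, with coordinates $x$ and $g$, and of one space $\lP(V_n)$ for each chain variable.
On $\lC(\cX)$, the valuation $\nu$ is monomial with rational weights.
So $\nu=\omega\ord_E$ for some $\omega>0$ and an exceptional prime divisor $E$ on a smooth projective birational model $\cY\to\cX$.

Give $x$ the price $2W$, and include it in $k(R)$.
Let $R\ne0$ be a polynomial in $x$, $g$, the chain variables and the test variables of one label $(a,\sigma)$.
Suppose that it is homogeneous in each polynomial variable, with total degree $e\ge0$ in the test variables.
By Lemma \ref{lem:basic}(1), (4) and Proposition \ref{prop:key},
\begin{equation}\label{eq:master}
\nu(R)-k(R)\le(1+3\delta)\frac{ea}N-Wd_x-d_g-\frac{34\delta}N\Sc.
\end{equation}

Define a curve class $\beta$ on $\cY$ as follows.
Its degree on the hyperplane class of each factor of $\cX$ is the price of that factor, $\beta\cdot E=\omega$, and it vanishes on the other exceptional prime divisors.
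Its degree on the strict transform of a hypersurface $R=0$ is $k(R)-\nu(R)$, which is non-negative by \eqref{eq:master} with $e=0$.
Thus $\beta$ is movable.

For each label, let $\cE$ be the sheaf on $\cY$ of linear forms in one test variable whose coefficients are regular away from $E$ and which satisfy $\nu\ge0$ along $E$.
It has rank $N$ and slope $a/N$.
We claim that
\begin{equation}\label{eq:slope}
\mu_{\max}(\cE)\le\mu(a,\sigma).
\end{equation}
This implies the proposition.
Indeed, a form $R$ spans a subsheaf of rank one and slope at least $\nu(R)-k(R)$ in a tensor product of symmetric powers of the sheaves $\cE$.
In characteristic zero, symmetric powers embed in tensor powers, so Theorem \ref{thm:tensor}(2) gives the required bound.

To prove \eqref{eq:slope}, take a saturated subsheaf of $\cE$ of largest slope, of rank $e$ with $1\le e\le N$.
Its determinant is spanned by an alternating multilinear form $R(Z_1,\dots,Z_e)$ with coprime polynomial coefficients, and
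\begin{equation}\label{eq:destab}
\nu(R)-k(R)=e\,\mu_{\max}(\cE)\ge ea/N.
\end{equation}
It suffices to show that $R$ is a constant multiple of some $R_J$.
By \eqref{eq:master} and \eqref{eq:destab},
\begin{equation}\label{eq:small}
d_x=0,\qquad d_g\le3\delta a,\qquad\Sc\le Na/10.
\end{equation}
From now on we consider only variables which occur in $R$.
They satisfy $2B_i\le N\delta a<a/2$.

Let $R_0$ be as in Lemma \ref{lem:basic}(4), so that $N\bar\nu(R_0)\ge(1-2\delta)\Sc+ea$.
Reduce $(R_0,0)$ one variable at a time, at the levels $A_i$ and $2B_i$.
Lemma \ref{lem:reduction} gives
\[
\int_0^\infty D(t)\,dt\le12\delta\Sc\le2N\delta a.
\]
Let $\phi(t)$ be the total degree of $R$ in the polynomial variables of weight greater than $t$.
For $t\ge a/2$, the non-negative integer $D(t)$ is congruent to $\phi(t)$ modulo $N$.
So $N$ divides $\phi(t)$ for all $t\ge a/2$ outside a set of measure at most $2N\delta a$.
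By \eqref{eq:small}, we have $0<\phi(t)<2N$ for $a/2\le t<a$, and $\phi(t)<N$ for $t\ge a$.
As $\phi$ is monotone, the polynomial variables fall into two groups.
The \textit{near} ones have weights in $[0.9a,1.1a]$ and total degree exactly $N$.
The \textit{far} ones have weights at most $0.6a$.
Let $\Sigma_{\rm f}$ be the contribution of the far ones to $\Sc$.
By \eqref{eq:destab},
\begin{equation}\label{eq:lower}
\nu(R)\ge(1-2\delta)(0.9a+\Sigma_{\rm f}/N).
\end{equation}

If $a<10N^2$, then $d_g=0$ and $\bar\nu(R)\ge\nu(R)$, and in this paragraph we change all the branches to $0$.
In both cases, write $R$ in terms of $g$, the far variables, and the $\widetilde P_i$ for the near variables.
Its degree in $g$ is now at most $a/5$, because $d_g+nN\le a/5$ when $a\ge10N^2$.
Suppose that the substitution $\widetilde P_i=(X-x)Q_i$ for all near variables leaves a non-zero polynomial.
Let $R_1$ be a non-zero coefficient of it with respect to the $Q_i$.
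Then $\deg_xR_1\le N$.
As in Lemma \ref{lem:basic}(3), we have $\nu(R)\le\nu(R_1)+5\delta\Sc$.
Lemma \ref{lem:basic}(4) and Lemma \ref{lem:reduction}, with $t^*=0.6a$ and $D_0=N$, now give
\[
\nu(R)\le0.2a+0.6a+(1+10\delta)\Sigma_{\rm f}/N+5\delta\Sc.
\]
As $\delta$ is small, this contradicts \eqref{eq:small} and \eqref{eq:lower}.

Hence $R$ vanishes whenever the near polynomials $\widetilde P_i$ have a common root.
Since it has degree $N$ in them, Lemma \ref{lem:invariant} shows that it is invariant under $SL(V_n)$ acting on them.
By the first fundamental theorem of invariant theory and by multi-homogeneity, $R$ is the determinant of the near $\widetilde P_i$ times a polynomial in the other variables.
That polynomial is constant, because the coefficients of $R$ are coprime.
By \eqref{eq:small}, at most $N/9$ chain variables are near.
This proves \eqref{eq:slope}.
\end{proof}

We next close up the chain by means of the Frobenius map.
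Put $\eta=\delta/(100N^2)$.
For an integer $M>i_0$, let $\cC$ be the system of all variables with index in $[-M,M)$.
In characteristic $p$, the additive group $\lF_r$ acts on it by $P_i(X)\mapsto P_i(X+c)$ and $g\mapsto g$.

\begin{prop}\label{prop:cyclic}
There exists $p_0>n$ with the following property.
For every prime $p\ge p_0$, there are arbitrarily large $M$ and powers $r$ of $p$ with
\begin{equation}\label{eq:r}
\rho^{2M}\le r\le(1+\eta)\rho^{2M}
\end{equation}
such that every $\lF_r$-invariant form $R$ on $\cC$ over $\overline{\lF}_p$ satisfies
\[
\nu_0(R)\le(1+6\eta)\sum k_id_i.
\]
Here $k_i$ runs over the prices of all the variables.
\end{prop}

\begin{proof}
Every variable satisfies $A_i\le2Nk_i$.
Choose integers $L'$ and $L$ with $\rho^{L'}\ge2N^2/\eta$ and $L\ge4N(L'+i_0)/\eta$.
Far from $[0,i_0]$, a shift of the index by $1$ multiplies all weights and prices by $\rho$.
So, up to scaling, there are only finitely many subsystems whose indices lie in an interval of length $L$.
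By Proposition \ref{prop:adm} and Lemma \ref{lem:modp}, the prices $(1+\eta)k_i$ are admissible on all of them over $\overline{\lF}_p$, for all $p\ge p_0$.
Given such a $p$, the multiples of $\log p$ return infinitely often to $[0,\log(1+\eta)]$ modulo $2\log\rho$.
This gives \eqref{eq:r} with $M$ as large as we wish.

View the indices as elements of $\lZ/2M\lZ$.
Divide this cycle into arcs of length at most $L$, separated by at most $4M/L$ gaps of length $L'$, and rotate the pattern uniformly at random.
Discard the variables whose index lies in a gap.
If a gap meets $[0,i_0]$, also discard $g$ and all variables of branch $1$.
Each variable is discarded with probability at most $2(L'+i_0)/L\le\eta/(2N)$.

Fix a rotation, and let $R'$ be a non-zero coefficient of $R$ with respect to the discarded variables.
By invariance and Lemma \ref{lem:basic}(3),
\begin{equation}\label{eq:discard}
\nu_0(R)=\nu_c(R)\le\nu_c(R')+2N\sum_{\rm discarded}k_id_i\qquad(c\in\lF_r).
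\end{equation}
Choose a gap which is an interval in $[-M,M)$.
For each remaining variable above this gap, replace its coefficients by their $r$-th powers, and divide its weights and price by $\rho^{2M}$.
We obtain a form $R''$ on a new system, whose data we mark with double primes.
Taylor expansion at a point of $\lF_r$ commutes with $r$-th powers, so \eqref{eq:r} gives
\[
\nu_c(R')\le\nu''_c(R'')\quad(c\in\lF_r),\qquad k_i''d_i''\le(1+\eta)k_id_i.
\]
The new system is a succession of arcs, each a scaled copy of one of the subsystems above.
By the choice of $L'$ and Lemma \ref{lem:basic}(5), applied to one arc at a time, the prices $(1+2\eta)k_i''$ are admissible on it.
Its indices lie in an interval of length $2M-L'$, so $nW''/r\le\eta k_i''$ for all $i$.
By Lemma \ref{lem:basic}(2), some $c\in\lF_r$ therefore satisfies
\[
\nu_c(R')\le(1+3\eta)\sum k_i''d_i''\le(1+5\eta)\sum k_id_i.
\]
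Insert this in \eqref{eq:discard} and average over the rotations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $p,M,r$ as in Proposition \ref{prop:cyclic}, with $M$ large.

\smallskip
\textit{The field.}
Over $\overline{\lF}_p$, let $\cX$ be the product of the projective line of $g$ and one space $\lP(V_n)$ for each other variable of $\cC$.
Put $\cX_0=\cX/\lF_r$.
The norm of the hyperplane class of the $i$-th factor is a globally generated class $H_i$ on $\cX_0$, and $\sum H_i$ is ample.
A section of $\sum d_iH_i$ pulls back to an invariant form of degrees $rd_i$ (at most $rd_g$ in $g$).
The valuation $\nu_0$ is $\omega$ times a divisorial valuation, for some $\omega>0$.
Its $r$ conjugates $\nu_c$ are distinct, so the covering $\cX\to\cX_0$ splits completely at it.

By Propositions \ref{prop:cyclic}, \ref{prop:volume} and \ref{prop:curve}, there are a model $\cY$ of $\cX_0$ on which $\nu_0=\omega\ord_E$, an integral curve $C\not\subset E$ on $\cY$, and a smooth point $y$ of $C$ lying on $E$, such that
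\[
C\cdot H_i\le(1+7\eta)r\lambda k_i,\qquad\text{where }\lambda=(C\cdot E)_y/\omega.
\]
We may take $y$ in any prescribed dense open subset of $E$.
So we may assume that the formal branch of $C$ at $y$ lifts to the normalization of $\cY$ in $\overline{\lF}_p(\cX)$, through the divisor of $\nu_0$.
Given finitely many non-zero rational functions on $\cX$, we may also assume that they have no other zero or pole through the lifted point.

Let $\lF_q\supset\lF_r$ be a field of definition for all these data.
Put $F=\lF_q(C)$, and let $T^{-1}$ be a uniformizer at $y$.
We obtain a $K$-point of $\cX$ whose image in $\cX_0$ is $F$-rational, and each of the given functions $\varphi$ satisfies
\begin{equation}\label{eq:general}
v(\varphi)=\lambda\nu_0(\varphi)
\end{equation}
at this point.
We denote its coordinates again by $g$ and $P_i$, with $P_i$ monic of degree $n$.
We apply \eqref{eq:general} to $g$, to the $y_{i,t}/y_{i,n}$, and to some determinants named below.
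In particular, the $P_i$ have integral coefficients, and
\begin{equation}\label{eq:heights}
h(P_i)\le(1+7\eta)\lambda k_i,\qquad h(g)\le2(1+7\eta)\lambda,\qquad v(g)=\lambda.
\end{equation}

Let $n\xi$ be the coefficient of $X^{n-1}$ in one of the $P_i$.
The group $\lF_r$ acts on $\xi$ by $\xi\mapsto\xi+c$.
Hence $\xi^r-\xi\in F$, $g\in F$, and $P_i(X-\xi)\in F[X]$.
Thus the $P_i$ lie in the $F$-vector space
\[
\cV=\{\Pi(X+\xi):\Pi\in F[X],\ \deg\Pi\le n\}.
\]
This space is stable under translation by elements of $F$.
Since $\xi^r-\xi\in F$, it is also stable under the map $P\mapsto P^{(s)}$ which raises the coefficients to the power $r^s$.

The determinant of $N$ elements of $\cV$ lies in $F$.
The conjugates of $P\in\cV$ have the form $P(X+c)$ with $c\in\lF_r$, so its Gauss norm is the same at all extensions of a given place of $F$.
Call $P$ \textit{primitive} if its Gauss norm at $v$ is $1$.
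Take $N$ primitive elements of $\cV$ and translate some of them by $g^{r^s}$.
Suppose that their determinant is non-zero, and that the corresponding generic determinant has degree at most $d$ in the translation parameter.
The product formula in $F$ then gives the Liouville inequality
\begin{equation}\label{eq:liouville}
v(\det)\le(\text{sum of the heights of the $N$ elements})+d\,h(g^{r^s}).
\end{equation}

\smallskip
\textit{Small polynomials.}
Let $s\ge1$, and put $v_s=v/(\lambda r^s)$ and $h_s=h/(\lambda r^s)$.
Assign to the variables of $\cC$ the values $P_i^{(s)}$ and $g^{r^s}$.
Near the ends of $\cC$, the sets $J(a,\sigma)$ may contain chain variables of index $\iota\pm2M$ with $\iota\in[-M,M)$.
To such a variable we assign $P_i^{(s\pm1)}$, where $P_i$ is the chain variable of index $\iota$.
By \eqref{eq:r}, \eqref{eq:general} and \eqref{eq:heights}, each coordinate at $x=0$ has $v_s$ at least $1-\eta$ times its weight, and each value has $h_s$ at most $1+9\eta$ times its price.

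For each label in $\cC$, we may assume that $R_J\ne0$ at these values, and that the $\widetilde P_i$ with $i\in J$ are linearly independent modulo the maximal ideal.
For $s=1$, this is \eqref{eq:general} applied to $R_J$ and to the minor formed by the coefficients of $X^2,\dots,X^{\#J+1}$.
The other $s$ follow by taking powers.

Let $(a,\sigma)$ be a label in $\cC$ with $\sigma=0$ or $a\le\rho^{i_0}$, and put $z=\sigma g^{r^s}$.
We claim that if a primitive $P\in\cV$ satisfies
\begin{equation}\label{eq:hyp}
v_s(P(z))\ge a,\qquad h_s(P)\le\Bigl(1+\frac\delta{2N}\Bigr)\frac aN,
\end{equation}
then
\begin{equation}\label{eq:concl}
v_s(P'(z))\ge4.9\,\delta a,\qquad h_s(P)\ge(1-3\delta)\frac aN.
\end{equation}

Regard $P$ as a value of a test variable with this label, and put it in place of one of $Z_1,\dots,Z_e$ in $R_J$.
The result has $v_s\ge(1-\eta)\nu(R_J)$.
Recall that $\nu(R_J)=k(R_J)+e\mu\le a$.
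If the result were non-zero, \eqref{eq:liouville} would give
\[
(1-\eta)\nu(R_J)\le(1+9\eta)(\nu(R_J)-\mu)+h_s(P).
\]
Then $h_s(P)\ge\mu-10\eta a$, which contradicts \eqref{eq:hyp} and Lemma \ref{lem:J}(1).
By Cramer's rule, it follows that
\[
\widetilde P=\sum_{i\in J}c_i\widetilde P_i.
\]
The independence modulo the maximal ideal gives $v(c_i)\ge0$.
Differentiating, we obtain $v_s(P'(z))\ge(1-\eta)\min_{i\in J}B_i$.
When $a<10N^2$, we use here that $v_s(g^{r^s})=1>B_i$.
With Lemma \ref{lem:J}(2), this proves the first inequality of \eqref{eq:concl}.

Now choose $i$ with $c_i\ne0$, and put $\widetilde P$ in place of $\widetilde P_i$ in $R_J$.
The result is $c_iR_J\ne0$, and up to sign it is a value of $R_{J\setminus\{i\}}$.
By \eqref{eq:liouville} and Lemma \ref{lem:J}(3), we find in the same way that $h_s(P)\ge k_i-10\eta a$.
With Lemma \ref{lem:J}(2), this proves the second inequality.

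\smallskip
\textit{Algebraic approximations.}
Put $\kappa=\delta/(7N)$.
Consider the two cases
\begin{equation}\label{eq:cases}
\zeta=\xi,\ b\text{ sufficiently large};\qquad\zeta=\xi+g^{r^s},\ s\ge1,\ \lambda r^s\le b\le\tfrac12\rho^{i_0}\lambda r^s.
\end{equation}
Let $\alpha$ have degree at most $n$ over $F$, and let $\Pi$ be its minimal polynomial, scaled to be primitive.
We show that, in both cases,
\begin{equation}\label{eq:final}
v(\zeta-\alpha)\ge b\quad\Longrightarrow\quad h(\Pi(X+\xi))>(1+\kappa)b/N.
\end{equation}

Suppose not.
Consecutive numbers of the form $\lambda r^sa$, with $s\ge1$ and $a$ the weight of a test variable of $\cC$, have ratio at most $1+\delta/(3N)$.
Let $b'\in[b,2b]$ satisfy $v(\Pi(\zeta))\ge b'$.
Rounding $b'$ down to such a number, we see that $P=\Pi(X+\xi)$ satisfies \eqref{eq:hyp}.
So \eqref{eq:concl} gives
\[
v(\Pi'(\zeta))\ge4\delta b',\qquad h(P)\ge(1-3.1\delta)b'/N.
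\]
Write $\Pi=(X-\alpha)\Pi_1$, where $\Pi_1$ has integral coefficients.
We can first take $b'=b$.
Since $\Pi'(\zeta)=\Pi_1(\zeta)+(\zeta-\alpha)\Pi_1'(\zeta)$, we get $v(\Pi_1(\zeta))\ge4\delta b$.
We can therefore take $b'=(1+4\delta)b$, which gives
\[
h(P)\ge(1-3.1\delta)(1+4\delta)b/N>(1+\kappa)b/N.
\]
This contradiction proves \eqref{eq:final}.

The first case of \eqref{eq:final} shows that $\xi$ does not have degree at most $n$ over $F$.
With \eqref{eq:translate}, it also gives $w_n^*(\xi;F)+1\le N/(1+\kappa)$.
So the theorem holds with $\varepsilon=\delta/21$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
We keep the notation of the previous proof.
For all large $s$ and all $b\ge\lambda r^s$, we have
\begin{equation}\label{eq:branch}
v(\xi+g^{r^s}-\alpha)\ge b\quad\Longrightarrow\quad h(\Pi(X+\xi))\ge(1+\kappa/2)b/N.
\end{equation}
For $b\le\frac12\rho^{i_0}\lambda r^s$, this follows from the second case of \eqref{eq:cases}.
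For larger $b$, apply the first case to $\alpha-g^{r^s}$.
By \eqref{eq:translate} and \eqref{eq:heights}, the translation changes the height by at most $3n\lambda r^s$, which is less than $\kappa b/(2N)$ by the choice of $i_0$.

Put $\beta_j=\sum_{l\le j}g^{r^{s_l}}\in F$.
Then $h(\beta_j)\le3\lambda r^{s_j}$ and $v(\xi_{\bf s}-\xi-\beta_j)=\lambda r^{s_{j+1}}$.
By Liouville's inequality, $\xi_{\bf s}-\xi$ is transcendental, and so is $\xi_{\bf s}$.

Let $\alpha$ have degree at most $n$, and suppose that $b=v(\xi_{\bf s}-\alpha)$ is large.
Choose $j$ with $\lambda r^{s_j}\le b<\lambda r^{s_{j+1}}$.
Then $v(\xi+g^{r^{s_j}}-(\alpha-\beta_{j-1}))\ge b$, and $h(\beta_{j-1})=o(b)$ as $b\to\infty$.
By \eqref{eq:branch} and \eqref{eq:translate},
\[
\log_qH(\alpha)\ge(1+\kappa/2-o(1))\,b/N.
\]
Hence $w_n^*(\xi_{\bf s};F)+1\le N/(1+\kappa/2)\le N-\delta/21$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
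Apply Theorem \ref{thm:main2}, for instance with $s_j=j^2$.
\end{proof}

\appendix
\section{Curves with prescribed heights}\label{sec:app}

The following proof uses the known idea of maximizing a volume; compare \cite{BDPP,BFJ09,BH22}.
We need a version which controls the intersection with the single prime divisor $E$.

\begin{prop}\label{prop:volume}
Let $\cX$ be a normal projective variety of dimension $D\ge3$ over an algebraically closed field.
Let $H_1,\dots,H_l$ be globally generated Cartier divisors with ample sum, and let $E$ be a prime divisor over $\cX$.
Let $0<k_i<k_i'$, and suppose that $\ord_E\le\sum k_id_i$ on the non-zero sections of $\sum d_iH_i$, for all integers $d_i\ge0$.
Then there are a normal projective birational model $\cY\to\cX$ containing $E$, and a very ample divisor $L$ on $\cY$, such that
\[
L^{D-1}\cdot H_i\le k_i'\,L^{D-1}\cdot E\qquad\text{for all }i.
\]
\end{prop}

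\begin{proof}
Choose rational numbers $k_i''$ with $k_i<k_i''<k_i'$, and fix a flag valuation whose first component is $\ord_E$.
On any birational model, the volume of a big divisor is $D!$ times the volume of its Okounkov body.
Moreover, every rational interior point of the body is the normalized value of a section of a multiple \cite{KK12,LM09}.

For a vector ${\bf d}$ of positive rational numbers, let $\Delta({\bf d})$ be the body of $\sum d_iH_i$.
Let $V({\bf d},\tau)$ be $D!$ times the volume of the part where the first coordinate is at least $\tau$.
Let $S({\bf d},\tau)$ be $(D-1)!$ times the volume of the slice where it equals $\tau$.
Put $\ell({\bf d},\tau)=\sum k_i''d_i-\tau$.
By the hypothesis, $V>0$ implies $\ell\ge\sum(k_i''-k_i)d_i$.
So ${\bf d}$ and $\Delta({\bf d})$ are bounded on the set where $\ell=1$ and $V>0$.
Let $V_0$ be the supremum of $V$ on this set.
By homogeneity, $V\le V_0\ell^D$ whenever $\ell>0$.

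Let $t>0$ be small and rational, and choose $({\bf d},\tau_0)$ with $\ell=1$ and $V>V_0-t^4$.
We have $V({\bf d},\tau_0+t^2)\le V_0(1-t^2)^D$, and $\partial V/\partial\tau=-DS$ almost everywhere.
Hence there is a rational $\tau\in(\tau_0,\tau_0+t^2)$ whose slice meets the interior of $\Delta({\bf d})$ and for which
\[
S({\bf d},\tau)\ge V_0-O(t^2),\qquad V({\bf d},\tau)\ge V_0-O(t^2).
\]
Consider the sections of $m\sum d_iH_i$ of order at least $m\tau$ along $E$.
Let $\cY$ be a normal model containing $E$ on which the moving part $mL$ of this linear system is free.
For sufficiently divisible $m$, the convex hull of the normalized values of these sections fills the truncated body and its slice, up to volume $t^2$.
A translate of this hull lies in the body of $L$, and a translate of its face at $\tau$ lies in the body of $L|_E$.
Therefore
\[
L^D\ge V_0-O(t^2),\qquad L^{D-1}\cdot E\ge V_0-O(t^2).
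\]
Sections of multiples of $L+tH_i$ give sections of multiples of $\sum d_jH_j+tH_i$ of normalized order at least $\tau$.
As $L$ and $H_i$ are nef, we obtain
\[
L^D+Dt\,L^{D-1}\cdot H_i\le(L+tH_i)^D\le V_0(1+tk_i'')^D.
\]
Thus $L^{D-1}\cdot H_i\le V_0k_i''+O(t)$.
Take $t$ small, add a small ample class to $L$, and pass to a multiple.
\end{proof}

\begin{lem}\label{lem:modp}
Let prices $k_i$ be admissible on a system over $\lC$, and let $\eta>0$.
Then the prices $(1+\eta)k_i$ are admissible over $\overline{\lF}_p$ for all large $p$.
\end{lem}

\begin{proof}
Let $\cX$ be the product of the projective spaces of all the variables and the projective line of $x$, and write $\nu=\omega\ord_E$.
Give $x$ the price $W$.
By Lemma \ref{lem:basic}(1) and Proposition \ref{prop:volume}, there are $\cY$ and $L$ with $\omega L^{D-1}\cdot H_i\le(1+\eta)k_iL^{D-1}\cdot E$.

These data are defined over a finitely generated ring.
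For all large $p$, they have a specialization over $\overline{\lF}_p$ in which $\cY$ and $E$ are integral, $\cY\to\cX$ is birational, $L$ is ample, and the intersection numbers are unchanged.
We may also require that $\cY$ is smooth at the generic point of $E$, and that $x$, $g$ and the $y_{i,t}/y_{i,n}$ keep their orders along $E$.
The divisor of a form $R$ in characteristic $p$ then contains $(\nu(R)/\omega)E$.
Intersecting it with $L^{D-1}$ proves the lemma.
\end{proof}

Over $\overline{\lF}_p$, the whole intersection with $E$ can be concentrated at one point.

\begin{prop}\label{prop:curve}
Let $\cY$ be a normal projective variety of dimension $D\ge3$ over $\overline{\lF}_p$.
Let $L$ be very ample, let $E$ be a prime divisor, and let $E^\circ\subset E$ be open and dense.
Then there are an integral curve $C\not\subset E$ and a point $y\in C\cap E^\circ$, smooth on $C$ and on $\cY$, such that
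\[
\frac{C\cdot H}{(C\cdot E)_y}\le\frac{L^{D-1}\cdot H}{L^{D-1}\cdot E}\qquad\text{for every nef divisor }H.
\]
\end{prop}

\begin{proof}
By Bertini's theorem, $D-2$ general members of $|L|$ cut out an integral surface $S$ on $\cY$ and an integral curve $\Gamma$ on $E$.
Choose $y\in\Gamma\cap E^\circ$ at which $\cY,E,S,\Gamma$ are smooth and $S$ meets $E$ transversally.
Put $e=L^{D-1}\cdot E=\deg\Gamma$.
Every line bundle of degree zero on $\Gamma$ is torsion, because the ground field is $\overline{\lF}_p$.
So $mL|_\Gamma$ has a section with divisor $me\cdot y$, for all sufficiently divisible $m$.
For large $m$, this section lifts to $S$.
After adding a section which vanishes on $\Gamma$, the lift has a divisor which is smooth at $y$.
Let $C$ be its component through $y$.
Then $(C\cdot E)_y=me$ and $C\cdot H\le mL^{D-1}\cdot H$.
\end{proof}

\end{document}
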